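\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RR}{\mathrm{R}}

\begin{document}
\title{A Finiteness Theorem for local fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

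\begin{abstract}
We prove Grothendieck's conjecture on local fundamental groups (SGA 2, XIII.3.1), in equal and in mixed characteristic. Let $A$ be a complete Noetherian local ring with algebraically closed residue field, whose irreducible components have dimension at least two and whose punctured spectrum is connected. Then the \'etale fundamental group of the punctured spectrum is topologically finitely generated, and its maximal prime-to-$p$ quotient is finitely presented.

More generally, we prove finite generation for the group classifying those covers of a normal local scheme which have a given branch locus and are tame in codimension one. For a normal singularity which deforms a reduced curve, the Milnor number of the curve bounds the number of generators, as it does over the complex numbers.
\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic exponent $p$. Let $A$ be an excellent henselian local ring with residue field $k$, for instance a complete Noetherian one, and put $X=\Spec A$.

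The basic finiteness result for \'etale fundamental groups is the following theorem of Grothendieck.

\begin{theorem}[{see \cite[XIII, Corollaire 2.12]{SGA1}}]\label{curves}
Let $C$ be a smooth projective connected curve of genus $g$ over an algebraically closed field, and let $\Sigma\subset C$ consist of $b\geq 1$ closed points. Then the tame fundamental group of $C\setminus\Sigma$ is topologically generated by $2g+b-1$ elements.
\end{theorem}

Grothendieck also showed that every connected proper $k$-scheme has a finitely generated fundamental group, and in \cite[XIII, Conjecture 3.1]{SGA2} he proposed a local counterpart. Suppose that $A$ is complete, that all irreducible components of $X$ have dimension at least two, and that the punctured spectrum $U$ is connected. The conjecture asserts that $\pi_1(U)$ is topologically finitely generated, and that its maximal prime-to-$p$ quotient $\pi_1^{(p')}(U)$ is finitely presented.

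We prove both assertions, for more general open subsets.

\begin{theorem}\label{main}
Let $U$ be a connected open subscheme of $X$.
\begin{enumerate}[(i)]
\item If $X\setminus U$ meets every irreducible component of $X$ in codimension at least two, then $\pi_1(U)$ is topologically finitely generated.
\item With no condition on $X\setminus U$, the profinite group $\pi_1^{(p')}(U)$ is finitely presented.
\end{enumerate}
\end{theorem}

The generators in both parts come from a single statement. If $A$ is normal, write $\pi_1^t(U;X)$ for the quotient of $\pi_1(U)$ classifying the covers which are tamely ramified at the points of codimension one of $X$.

\begin{theorem}\label{tame}
If $A$ is normal, then $\pi_1^t(U;X)$ is topologically finitely generated for every nonempty open subscheme $U$ of $X$.
\end{theorem}

Some comments on these statements and on earlier work are in order.
\begin{enumerate}[(i)]
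\item The codimension hypothesis in Theorem \ref{main}.(i) is necessary: in characteristic $p>0$, the field $k((t))$ has infinitely many Artin--Schreier extensions. The hypothesis holds for the regular locus of a normal singularity, isolated or not.

\item The classical approach, going back to Mumford, is to resolve the singularity and work along the exceptional divisor. For normal surfaces it controls the prime-to-$p$ quotient, see Grothendieck--Murre \cite{GM} and Cutkosky--Srinivasan \cite{CS}. Alterations give prime-to-$p$ finiteness results for varieties of any dimension \cite{Org03}, and there is a recent finiteness theorem for tame fundamental groups of rigid spaces \cite{AHLS}.

A cover of the punctured spectrum can however be wildly ramified along the exceptional divisor, already for rational double points \cite{Artin}. Theorems \ref{main}.(i) and \ref{tame} impose no condition at valuations centred at the closed point.

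\item For the full group, the strongest earlier result known to us is due to Gabber. He showed that $\HH^1(U,G)$ is finite for every finite group $G$ when $A$ is normal and $X\setminus U$ has codimension at least two \cite[Expos\'e XXI]{ILO}. This is weaker than finite generation, as the product of the groups $(\mathbb{Z}/\ell)^{\ell}$ over all primes $\ell$ shows. Theorem \ref{main}.(i) gives $|\HH^1(U,G)|\leq |G|^d$ with $d$ independent of $G$.

\item Our proof of Theorem \ref{tame} uses no form of resolution. We regard $X$ as a germ of a family of curves and complete it to a projective family. The covers are extended across the new part by the Harbater--Katz--Gabber construction \cite{Har80, Katz86} and formal patching. This way of compactifying covers is known; over a discrete valuation ring, see in particular Sa\"idi \cite{Saidi}. What we add is the observation that, for the covers in question, the compactified generic fibre stays geometrically connected and is tame, with genus and branch locus independent of the cover. Theorem \ref{curves} then applies to all of them at once.

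\item We obtain the relations in Theorem \ref{main}.(ii) from Lubotzky's cohomological criterion, as Esnault--Shusterman--Srinivas \cite{ESS} do for projective varieties (see also \cite{LSS}). The bound on Betti numbers which this requires is proved by following Gabber's proof of constructibility \cite[Expos\'es XII, XIII]{ILO} and keeping track of ranks. Orgogozo \cite{Org19} has closely related uniform bounds. We do not decide whether the full group in Theorem \ref{main}.(i) is finitely presented; this is not part of Grothendieck's conjecture.
\end{enumerate}

The method also gives explicit bounds. Let $\overline A$ be a reduced complete Noetherian local ring of dimension one which contains its residue field $k$. Let $b$ be its number of branches and $\delta$ its colength in its normalization. Its Milnor number is
\[
\mu(\overline A)=2\delta-b+1.
\]

\begin{theorem}\label{milnor}
Suppose that $A$ is complete and normal. Let $R\to A$ be a flat local homomorphism, where $R$ is a complete regular local ring with the same residue field, and assume that $\overline A=A/\m_RA$ is reduced of dimension one. Let $U\subseteq X$ be an open subscheme which contains the generic points of $\Spec\overline A$ and whose complement has codimension at least two. Then $\pi_1(U)$ is topologically generated by $\mu(\overline A)$ elements.
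\end{theorem}

The paper is organized as follows. Section 2 collects what we need about tame covers, canonical extensions and patching. In section 3, we state the technical form of the result, Theorem \ref{technical}, and deduce Theorems \ref{tame} and \ref{main}.(i) from it. Section 4 proves Theorem \ref{technical}, and section 5 proves Theorem \ref{main}.(ii). Section 6 contains the proof of Theorem \ref{milnor}, a variant for finite residue fields, and examples.

\subsection*{Notation}
A cover is a finite \'etale morphism, unless we call it branched. Generation of profinite groups is always meant topologically. A profinite group is generated by $d$ elements if and only if each of its finite continuous quotients is. If $k$ has characteristic zero then $p=1$, and every integer is prime to $p$.

The letter $R$ denotes a complete regular local ring with maximal ideal $\m_R$, residue field $k$ and fraction field $K$. We write $t$ for the coordinate on $\PP^1_R$, and $s=t^{-1}$. We put
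\[
R\langle s\rangle=\varprojlim_j\,(R/\m_R^j)[s],\qquad \cE=\varprojlim_j\,(R/\m_R^j)((t)).
\]
Thus $R\langle s\rangle$ is a regular domain, and $\cE$ is a complete local ring with residue field $k((t))$. Both $R[[t]]$ and $R\langle s\rangle$ map to $\cE$.

\section{Background}
\subsection{Tame covers}
Let $X$ be a normal integral Noetherian scheme with function field $F$, and let $U$ be a nonempty open subscheme. A finite Galois extension $L/F$ is \textbf{tame in codimension one} if, at each point of codimension one of $X$, its ramification index is invertible and its residue field extensions are separable. The finite quotients of $\pi_1^t(U;X)$ are the Galois groups of the extensions which are tame in codimension one and come from covers of $U$.

We use the following standard facts, for which see \cite[\S 2]{GM} and \cite[X, \S 3 and XIII, \S 5]{SGA1}.
\begin{enumerate}[(T1)]
\item Let $O\subseteq O'$ be a local extension of discrete valuation rings, and let $L/\Frac O$ be a tame Galois extension. Then a compositum $L\cdot\Frac O'$ is tame over $O'$. It is unramified if the ramification index of $L$ divides that of $O'/O$.
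\item (Purity.) The normalization of a regular integral scheme in a finite separable extension which is unramified in codimension one is \'etale over it.
\end{enumerate}

The next lemma is a consequence of the theory of descent.

\begin{lemma}[{see \cite[IX, 4.7 and 5.1]{SGA1}}]\label{descent}
Let $U'\to U$ be a finite surjective morphism of Noetherian schemes, with $U$ connected. For suitable choices of paths, $\pi_1(U)$ is generated by the images of the fundamental groups of the connected components of $U'$, together with finitely many further elements.
\end{lemma}

\subsection{Canonical extensions and their lifts}
Write $\Gm=\Spec k[t,t^{-1}]$. A cover of $\Gm$ is \textbf{special} if it is tame at $s=0$ and, when $p>1$, its monodromy group has a unique Sylow $p$-subgroup. Kummer covers of degree prime to $p$ are special.

\begin{theorem}[{Katz--Gabber, \cite[Theorem 1.4.1]{Katz86}}]\label{KG}
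Restriction is an equivalence from the category of special covers of $\Gm$ to the category of covers of $\Spec k((t))$.
\end{theorem}

In characteristic zero this is clear, as all connected covers on both sides are Kummer.

\begin{lemma}\label{lift}
There is a functor $W\mapsto\Spec D(W)$, from covers of $\Gm$ which are tame at $s=0$ to finite flat $R\langle s\rangle$-schemes, with the following properties.
\begin{enumerate}[(i)]
\item The ring $D(W)$ is normal.
\item The algebra $D(W)[1/s]$ is \'etale over $R\langle s\rangle[1/s]$, and its reduction modulo $\m_R$ is naturally isomorphic to $\cO(W)$.
\item The algebra $D(W)\otimes_{R\langle s\rangle}K((s))$ is tamely ramified over $K[[s]]$.
\item If $W$ is the Kummer cover of degree $e$, then $D(W)=R\langle s^{1/e}\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $n$ prime to $p$ and divisible by all ramification indices of $W$ over $s=0$, and put $u^n=s$. By (T1), the pullback of $W$ to $\Spec k[u,u^{-1}]$ extends uniquely to a cover of $\Spec k[u]$. This cover is equivariant for the group $\mu_n\subset R^\times$.

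The ring $R\langle u\rangle$ is $\m_R$-adically complete. So the cover and the action lift uniquely and functorially to a finite \'etale $R\langle u\rangle$-algebra $D_n$. Set $D(W)=D_n^{\mu_n}$. If $n$ divides $n'$, then $D_{n'}$ is the base change of $D_n$, so $D(W)$ is canonically independent of $n$.

As $n$ is invertible, $D(W)$ is a direct summand of $D_n$, hence finite and flat over $R\langle s\rangle$, and its formation commutes with base change. It is normal because $D_n$ is regular. Galois descent gives
\[
D(W)\otimes_{R\langle s\rangle}R\langle u\rangle[1/u]\cong D_n[1/u],
\]
which implies (ii). It also shows that the algebra in (iii) becomes unramified over $K((u))$, so it is tame. For (iv), take $n=e$.
\end{proof}

\subsection{Formal patching}
The morphism
\begin{equation}\label{ff}
\Spec R[[t]]\ \sqcup\ \Spec R\langle s\rangle\longrightarrow\PP^1_R
\end{equation}
is flat, and its image contains all closed points. It is therefore faithfully flat.

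\begin{proposition}[{compare \cite[\S 3.2]{Har03}}]\label{patch}
Pullback along \eqref{ff} is a tensor equivalence between the category of coherent sheaves on $\PP^1_R$ and the category of triples $(M_0,M_\infty,\iota)$. Here $M_0$ is a finite $R[[t]]$-module, $M_\infty$ is a finite $R\langle s\rangle$-module, and
\[
\iota: M_0\otimes_{R[[t]]}\cE\to M_\infty\otimes_{R\langle s\rangle}\cE
\]
is an isomorphism. Consequently, the same statement holds for finite algebras.
\end{proposition}
\begin{proof}
Modulo $\m_R^j$, this is formal glueing of coherent sheaves along the divisor $t=0$ of a Noetherian scheme \cite[Tag 05ES]{Stacks}. Pass to the limit over $j$ and apply Grothendieck's existence theorem \cite[Th\'eor\`eme 5.1.4]{EGA3}.
\end{proof}

\section{The main statement and its consequences}
\subsection{Projections}
\begin{definition}\label{defproj}
Let $A$ be complete and normal. A \textbf{projection} $(R,t,P)$ of $A$ consists of
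\begin{enumerate}[(i)]
\item a finite injective homomorphism $R[[t]]\to A$, and
\item a monic polynomial $P\in R[t]$, congruent to $t^{\deg P}$ modulo $\m_R$, such that $A[1/P]$ is \'etale over $R[[t]][1/P]$.
\end{enumerate}
Its \textbf{degree} is the degree of $\Frac A$ over $\Frac R[[t]]$.
\end{definition}

We find projections by means of two known theorems.

The first is the Cohen--Gabber theorem \cite[Expos\'e IV, Th\'eor\`eme 2.1.1]{ILO}. It says that a reduced equidimensional complete Noetherian local ring of equal characteristic, with residue field $k$, is finite, torsion-free and generically \'etale over a subring $k[[t_1,\dots,t_m]]$. In characteristic zero this is Cohen's structure theorem.

The second is Epp's theorem (\cite{Epp}, \cite[Tag 09F9]{Stacks}). Let $V_0\subseteq O$ be a local extension of discrete valuation rings of mixed characteristic, with $V_0$ complete. Suppose that their residue fields $k\subseteq\kappa$ satisfy $\bigcap_j\kappa^{p^j}=k$. Then there is a finite extension $V$ of $V_0$ such that every localization at a maximal ideal of the normalization of $O\otimes_{V_0}V$ has ramification index one over $V$.

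\begin{proposition}\label{existproj}
Let $A$ be complete and normal of dimension $d\geq 2$, and let $U\subseteq X$ be a nonempty open subscheme. After replacing $A$ by its normalization in a finite extension of $\Frac A$, and $U$ by its preimage, there is a projection $(R,t,P)$ of $A$ for which one of the following holds.
\begin{enumerate}[(a)]
\item $\Spec A[1/P]\subseteq U$.
\item $R=V[[t_1,\dots,t_{d-2}]]$ for a complete discrete valuation ring $V$ with uniformizer $\varpi$, the ring $A/\varpi A$ is reduced, and $\Spec A[1/\varpi P]\subseteq U$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $A$ has equal characteristic. Write it as a finite, generically \'etale extension of $k[[t_1,\dots,t_d]]$. Choose a nonzero $h$ in this subring which vanishes on the branch locus and on the image of $X\setminus U$. After a substitution $t_i\mapsto t_i+t_d^{n_i}$ for $i<d$, we have $h(0,\dots,0,t_d)\neq 0$. Put $R=k[[t_1,\dots,t_{d-1}]]$ and $t=t_d$, and let $P$ be the Weierstrass polynomial of $h$. Then (a) holds.

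Now suppose that $A$ has mixed characteristic, so that it contains $V_0=W(k)$. Let $\mathfrak{q}$ be a minimal prime over $p$. Its residue field $\kappa$ is the fraction field of a complete normal local $k$-algebra $A'$ with residue field $k$. A nonzero element of $\bigcap_j\kappa^{p^j}$ has valuation zero at all primes of height one of $A'$, so it lies in $A'$. Since $A'$ is normal, it then lies in $\bigcap_j (A')^{p^j}=k$. Hence Epp's theorem applies to $V_0\subseteq A_{\mathfrak{q}}$.

The conclusion of Epp's theorem persists if $V$ is enlarged to a finite extension $V'$. Indeed, if $O'$ is a discrete valuation ring of ramification index one over $V$, then the quotient of $O'\otimes_VV'$ by a uniformizer of $V'$ is the residue field of $O'$.

We can thus choose one $V$ for all of the finitely many $\mathfrak{q}$, and replace $A$ by its normalization in a compositum of $\Frac A$ and $\Frac V$. Then $A/\varpi A$ is equidimensional and generically reduced. It has no embedded primes because $A$ is normal, so it is reduced.

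Apply the Cohen--Gabber theorem to $A/\varpi A$ and lift the parameters to $A$. As $k$ is perfect, the coefficient field of $A/\varpi A$ is the image of $V$. We obtain a finite injective map $V[[t_1,\dots,t_{d-1}]]\to A$ which is \'etale over the prime $(\varpi)$. So there is an element $h$ of the subring, not divisible by $\varpi$, such that $h$ vanishes on the branch locus and $\varpi h$ vanishes on the image of $X\setminus U$. Changing coordinates and applying Weierstrass preparation as before, we arrive at (b).
\end{proof}

\subsection{Comparison with a curve}
The following theorem will be proved in section 4.

\begin{theorem}\label{technical}
Let $A$ be complete and normal, with a projection $(R,t,P)$ of degree $N$. There are a smooth projective connected curve $C_A$ over $\overline K$ and a morphism $t:C_A\to\PP^1_{\overline K}$ of degree $N$, with the following properties.
\begin{enumerate}[(i)]
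\item Every finite quotient $G$ of $\pi_1^t(\Spec A[1/P];X)$ is the group of a connected, tamely branched Galois cover of $C_A$ whose branch points lie over $\infty$ and the roots of $P$.
\item If the extension of $\Frac A$ corresponding to $G$ is unramified in codimension one, this cover is branched only over $\infty$.
\item Let $R\to R'$ be a finite flat local homomorphism of complete regular local rings such that $A'=A\otimes_RR'$ is normal. Then the curve $C_{A'}$ attached to $(R',t,P)$ is isomorphic to $C_A$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{tame}]
We first reduce to the situation of Proposition \ref{existproj}. Let $X_1$ be the spectrum of the completion $\widehat A$, or of the normalization of $A$ in a finite field extension, and let $U_1$ be the preimage of $U$. Points of codimension one of $X_1$ lie over points of codimension at most one of $X$. So (T1) provides a homomorphism
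\[
\pi_1^t(U_1;X_1)\to\pi_1^t(U;X).
\]

For the completion, this map is surjective. Indeed, the normalization $B$ of $A$ in a finite extension is finite, local and excellent. Hence $B\otimes_A\widehat A=\widehat B$ is a normal local ring, and in particular a domain.

For a finite extension, the image has finite index by Galois theory.

In both cases, finite generation of the source implies finite generation of the target. If $\dim A\leq 1$, the group in question is procyclic. We may therefore assume that $A$ is complete and has a projection $(R,t,P)$ as in Proposition \ref{existproj}. Let $N$ be its degree, let $g$ be the genus of $C_A$, and put
\[
c=2g+N(\deg P+1).
\]

In case (a), Theorems \ref{technical} and \ref{curves} show that every finite quotient of $\pi_1^t(U;X)$ is generated by $c$ elements.

In case (b), let $G=\Gal(L/\Frac A)$ be a finite quotient. Choose $n$ prime to $p$ and divisible by the ramification indices of $L$ along $\varpi=0$. Put
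\[
R'=R[\varpi^{1/n}],\qquad A'=A\otimes_RR'.
\]
The local ring $A'$ is finite free over $A$, so it satisfies Serre's condition $(S_2)$. It is regular in codimension one, because $A'[1/\varpi]$ is \'etale over $A[1/\varpi]$ and $A'/\varpi^{1/n}A'=A/\varpi A$ is reduced. Thus $A'$ is a normal domain, and $\Frac A'$ is a cyclic extension of $\Frac A$.

The Galois group $G'$ of $L\cdot\Frac A'$ over $\Frac A'$ is then a normal subgroup of $G$ with cyclic quotient. By (T1), this extension is tame in codimension one on $\Spec A'$, and unramified in codimension one on $\Spec A'[1/P]$. The latter scheme is regular, being \'etale over $R'[[t]]$. By (T2), $G'$ is a quotient of $\pi_1^t(\Spec A'[1/P];\Spec A')$.

Theorem \ref{curves} and parts (i) and (iii) of Theorem \ref{technical} now show that $G'$ is generated by $c$ elements. Hence $G$ is generated by $c+1$ elements, and this number does not depend on $G$.
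\end{proof}

\begin{corollary}\label{generation}
Let $U$ be a connected open subscheme of $X$. Then $\pi_1^{(p')}(U)$ is finitely generated. If $X\setminus U$ meets every irreducible component of $X$ in codimension at least two, then $\pi_1(U)$ is finitely generated.
\end{corollary}
\begin{proof}
The normalization of $X_{\mathrm{red}}$ is finite over $X$. It is a disjoint union of spectra $X_i$ of excellent henselian normal local rings with residue field $k$. Let $U_i\subseteq X_i$ be the preimage of $U$, and discard those which are empty.

Each $\pi_1^{(p')}(U_i)$ is a quotient of $\pi_1^t(U_i;X_i)$, so it is finitely generated by Theorem \ref{tame}. Under the codimension hypothesis, $X_i\setminus U_i$ has codimension at least two, since $A$ is universally catenary. In that case $\pi_1(U_i)=\pi_1^t(U_i;X_i)$. Both claims now follow from Lemma \ref{descent}.
\end{proof}

This includes Theorem \ref{main}.(i).

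\section{Generators}
In this section we prove Theorem \ref{technical}. Fix a projection $(R,t,P)$ of $A$, of degree $N$.

Let $B$ be the normalization of $A$ in a finite extension of $\Frac A$, and assume that $B[1/P]$ is \'etale over $A[1/P]$. The case $B=A$ is allowed. The ring $B$ is a complete normal local domain with residue field $k$.

The polynomial $P$ is a unit in $\cE$, so $B\otimes_{R[[t]]}\cE$ is a finite \'etale $\cE$-algebra. Its reduction is the finite \'etale $k((t))$-algebra $(B/\m_RB)[1/t]$. Let $W_B\to\Gm$ be the special cover which corresponds to this algebra under Theorem \ref{KG}.

By Lemma \ref{lift}.(ii), $D(W_B)\otimes_{R\langle s\rangle}\cE$ is a finite \'etale $\cE$-algebra with the same reduction. As $\cE$ is complete, the identification of the reductions lifts uniquely to an isomorphism
\[
\iota:B\otimes_{R[[t]]}\cE\to D(W_B)\otimes_{R\langle s\rangle}\cE.
\]
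By Proposition \ref{patch}, the triple $(B,D(W_B),\iota)$ defines a finite morphism
\[
\cY(B)\to\PP^1_R.
\]
Every step of this construction is functorial in $B$.

\begin{lemma}\label{integral}
The scheme $\cY(B)$ is normal and integral. It is \'etale over the open subscheme $\Spec R[t][1/P]$ of $\PP^1_R$, and its generic fibre $\cY(B)_K$ is geometrically integral.
\end{lemma}
\begin{proof}
The pullback of $\cY(B)$ along the faithfully flat map \eqref{ff} is $\Spec B\sqcup\Spec D(W_B)$. It follows by descent that $\cY(B)$ is normal, that its structure sheaf is torsion-free over $\PP^1_R$, and that it is \'etale over $\Spec R[t][1/P]$.

By torsion-freeness, each irreducible component dominates $\PP^1_R$, and being finite it surjects onto $\PP^1_R$. But $B$ is local, so there is exactly one point of $\cY(B)$ over the closed point $(\m_R,t)$. All components pass through this point, and normality forces $\cY(B)$ to be integral.

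Since $P(1)$ is a unit, $\cY(B)$ is \'etale over the section $t=1$. The ring $R$ is strictly henselian, so this section lifts to $\cY(B)$. Thus $\cY(B)_K$ is an integral curve with a smooth $K$-rational point, and such a curve is geometrically integral.
\end{proof}

Put $\cX=\cY(A)$, and let $C_A$ be the normalization of $\cX_{\overline K}$. This is a smooth projective connected curve of degree $N$ over $\PP^1_{\overline K}$.

Now let $G$ be a finite quotient of $\pi_1^t(\Spec A[1/P];X)$. Let $B$ be the normalization of $A$ in the corresponding Galois extension, and put $\cY=\cY(B)$. By functoriality, $G$ acts on $\cY$ over $\cX$.

\begin{lemma}\label{torsor}
The morphism $\cY\to\cX$ is a $G$-torsor over $\Spec R[t][1/P]$.
\end{lemma}
\begin{proof}
We can check this after the base change \eqref{ff}. Over $R[[t]][1/P]$ it holds by assumption. The map $G\times W_B\to W_B\times_{W_A}W_B$ is a morphism of covers of $\Gm$ which is an isomorphism over $k((t))$, so it is an isomorphism. Likewise $W_B\to W_A$ is surjective. Hence $W_B\to W_A$ is a $G$-torsor.

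The schemes $\Spec D(W_B)[1/s]$ and $\Spec D(W_A)[1/s]$ are covers of the connected scheme $\Spec R\langle s\rangle[1/s]$, and they restrict to $W_B$ and $W_A$ on $\Gm$. So they form a $G$-torsor by the same argument.
\end{proof}

\begin{lemma}\label{generictame}
The branched cover of regular curves $\cY_K\to\cX_K$ is tame at every closed point. If $B$ is unramified over $A$ in codimension one, it is unramified away from $t=\infty$.
\end{lemma}
\begin{proof}
By Lemma \ref{torsor}, we need only consider the points over $\infty$ and over $P=0$. Over $\infty$, the map $\cY_K\to\PP^1_K$ is tame by Lemma \ref{lift}.(iii), and therefore so is $\cY_K\to\cX_K$.

For each $j$, Weierstrass division gives $R[t]/(P^j)\cong R[[t]]/(P^j)$. The preimages of the closed subscheme $\Spec R[t]/(P^j)$ in $\cX$ and $\cY$ are therefore $\Spec A/P^jA$ and $\Spec B/P^jB$.

A point $x$ of $\cX_K$ with $P(x)=0$ thus corresponds to a minimal prime $\mathfrak{q}$ over $PA$, which has height one. Localizing and passing to the limit over $j$, we get
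\[
\widehat\cO_{\cX,x}\cong\widehat{A_{\mathfrak{q}}},\qquad
\cY\times_{\cX}\Spec\widehat\cO_{\cX,x}\cong\Spec\bigl(B\otimes_A\widehat{A_{\mathfrak{q}}}\bigr).
\]
So the ramification of $\cY_K$ over $x$ is that of $B$ over $\mathfrak{q}$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{technical}]
Let $C_B$ be the normalization of $\cY_{\overline K}$. It is connected by Lemma \ref{integral}, and it is a branched Galois cover of $C_A$ with group $G$ by Lemma \ref{torsor}.

The local ring of $C_A$ at a closed point is a discrete valuation ring dominating the local ring of $\cX_K$ at a closed point. So (T1) and Lemma \ref{generictame} show that $C_B\to C_A$ is tame, and that it is unramified wherever $\cY_K\to\cX_K$ is. This argument does not require $K$ to be perfect or $\cX_K$ to be smooth. It proves (i) and (ii).

For (iii), note that $R'$ is finite free over $R$. Hence each of the rings $R[[t]]$, $R\langle s\rangle$ and $\cE$ becomes the corresponding ring for $R'$ after tensoring with $R'$. We have $A'/\m_{R'}A'=A/\m_RA$, so $W_{A'}=W_A$. By uniqueness of \'etale lifts, the triple which defines $\cY(A')$ is the base change of the triple which defines $\cY(A)$. Thus $\cY(A')\cong\cX\otimes_RR'$, and the geometric generic fibres agree.
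\end{proof}

\section{Relations}
We return to an arbitrary excellent henselian local ring $A$ with residue field $k$, and fix an open subscheme $U$ of $X$.

By a \textbf{$p'$-sheaf} on a scheme we mean the locally constant sheaf attached to a torsor under a finite group $G$ of order prime to $p$ and a finite-dimensional representation of $G$ over $\Fl$, for some prime $\ell\neq p$. Pullbacks of $p'$-sheaves are $p'$-sheaves. On a connected scheme, so are their locally constant subquotients. All constants in this section are independent of $G$ and of $\ell$.

\begin{theorem}\label{betti}
For each $q\geq 0$ there is a constant $c$ such that
\[
\dim\HH^q(U,M)\leq c\cdot\rk M
\]
for every $p'$-sheaf $M$ on $U$.
\end{theorem}

The proof has three steps. Step A treats varieties over a field, Step B treats regular $A$-schemes with a normal crossings boundary, and Step C passes to the general case by descent.

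\subsection*{Step A}
The following lemma is proved by the usual combination of Euler characteristics and weak Lefschetz, as in \cite{Katz01}.

\begin{lemma}\label{stepA}
Let $Y$ be an affine scheme of finite type over an algebraically closed field $k$ of characteristic exponent $p$. Let $a:S\to Y$ be an immersion, with $S$ smooth and affine of pure dimension $n$. Then there is a constant $c$ such that
\[
\sum_i\dim\HH^i(Y,a_!M)\leq c\cdot\rk M
\]
for every $p'$-sheaf $M$ on $S$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{euler}
\chi(Y,a_!M)=\chi_c(Y,a_!M)=\chi_c(S,M)=\chi_c(S)\cdot\rk M,
\end{equation}
and $\chi_c(S)$ does not depend on $\ell$. For $\ell$-adic representations of $G$, the first equality is Laumon's theorem \cite{Laumon}. The last one is Deligne's theorem on sheaves with monodromy of order prime to $p$ \cite[\S 2]{Illusie}. The case of $\Fl$-representations follows by additivity, since the decomposition map from the Grothendieck group of representations in characteristic zero is surjective \cite[\S 16.1]{Serre}.

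We argue by induction on $n$, allowing the field to vary. The case $n=0$ is clear.

The morphism $a$ is affine and quasi-finite, so $a_!M[n]$ is perverse, and $\HH^i(Y,a_!M)=0$ for $i>n$ (see \cite[4.1.1, 4.1.3]{BBD}). Embed $Y$ in an affine space. The weak Lefschetz theorem for perverse sheaves (\cite[Lemma 3.3]{Bei}, \cite[Appendix]{Katz93}) says that the restriction map
\[
\HH^i(Y,a_!M)\to\HH^i(Y\cap H,a_!M)
\]
is injective for $i<n$, for all hyperplanes $H$ in a dense open set depending on $M$.

To remove this dependence, extend scalars to an algebraically closed field $k'$ of infinite transcendence degree over $k$. This does not change cohomology. The hyperplanes over $k'$ which are generic over $k$ are Zariski dense, and they form one orbit under $\mathrm{Aut}(k'/k)$. So any one of them works for all $M$ defined over $k$.

Fix such an $H$. Then $S\cap H$ is empty or smooth of pure dimension $n-1$, so the induction hypothesis bounds $\HH^i(Y,a_!M)$ for $i<n$. The bound for $i=n$ follows from \eqref{euler}.
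\end{proof}

\subsection*{Step B}
Let $T$ be a separated $A$-scheme of finite type. Write $T_k$ for its closed fibre, and $j:U_T\to T$ for the preimage of $U$. For a $p'$-sheaf $M$ on $U$, put
\[
\Psi^q(T,M)=\HH^q\bigl(T_k,(\RR j_*M)|_{T_k}\bigr),
\]
where we also write $M$ for its pullback to $U_T$. These groups are contravariant in $T$. Since $A$ is strictly henselian,
\begin{equation}\label{psiX}
\Psi^q(X,M)=\HH^q(U,M).
\end{equation}

We call $T$ \textbf{good} if it is affine and one of the following holds: $U_T$ is empty, or $T$ is regular and $U_T$ is the complement of a strict normal crossings divisor whose components are principal.

\begin{lemma}\label{stepB}
If $T$ is good, then for each $q$ there is a constant $c$ such that $\dim\Psi^q(T,M)\leq c\cdot\rk M$ for every $p'$-sheaf $M$ on $U$.
\end{lemma}
\begin{proof}
We may assume that $U_T$ is nonempty. Let $z_1,\dots,z_m$ be equations for the components of the divisor. Stratify $(T_k)_{\mathrm{red}}$ by finitely many smooth connected affine subschemes $S$, on each of which every $z_i$ is either zero or invertible.

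Any sheaf on $T_k$ is an iterated extension of the extensions by zero of its restrictions to the strata. By Lemma \ref{stepA}, it thus suffices to prove the following for each $S$ and each $q$: the sheaf $(\RR^qj_*M)|_S$ is an iterated extension of $p'$-sheaves whose ranks add up to at most a constant times $\rk M$.

Say that $z_1,\dots,z_r$ vanish on $S$, and shrink $T$ so that the other $z_i$ are invertible. Let $M$ come from a $G$-torsor, with $n=|G|$. The scheme
\[
T'=T[z_1^{1/n},\dots,z_r^{1/n}]
\]
is regular, and the preimage $j':U_{T'}\to T'$ of $U$ is again the complement of a strict normal crossings divisor. The reduced preimage of $S$ in $T'$ maps isomorphically to $S$, and $U_{T'}\to U_T$ is a torsor under $\Delta=\mu_n^r$.

By (T1) and (T2), the $G$-torsor extends to $T'$. So $M$ extends to a $p'$-sheaf $M'$ on $T'$. Gabber's absolute purity theorem \cite[Expos\'e XVI, \S 3.1]{ILO} gives
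\[
(\RR^bj'_*M)|_S\cong M'|_S\otimes{\textstyle\bigwedge^b}\bigl(\Fl(-1)^r\bigr).
\]
Call this sheaf $M_b$. As $\Fl(1)$ is constant on $S$, it is a $p'$-sheaf of rank at most $2^r\rk M$, with an action of $\Delta$. The Hochschild--Serre spectral sequence reads
\[
\HH^a(\Delta,M_b)\Longrightarrow(\RR^{a+b}j_*M)|_S.
\]
Compute the left-hand side with the tensor product of the periodic resolutions for the $r$ cyclic factors of $\Delta$. This exhibits it as a locally constant subquotient of a sum of at most $(a+1)^r$ copies of $M_b$, which proves the claim.
\end{proof}

\subsection*{Step C}
Call a morphism $T'\to T$ \textbf{elementary} if it is proper and surjective, or if it is the disjoint union of the members of a finite open covering. Write $T'_a$ for the $(a+1)$-fold fibre product of $T'$ over $T$.

\begin{lemma}\label{stepC}
If $T'\to T$ is elementary, there is a spectral sequence
\[
E_1^{a,b}=\Psi^b(T'_a,M)\Longrightarrow\Psi^{a+b}(T,M).
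\]
\end{lemma}
\begin{proof}
For an open covering, this is the \v{C}ech spectral sequence on $T_k$.

Let $T'\to T$ be proper and surjective, with augmentation $\epsilon:T'_\bullet\to T$. Cohomological descent over $U_T$ gives $\RR j_*M\cong\RR\epsilon_*\RR j_{\bullet*}M$. All complexes involved are concentrated in nonnegative degrees. So proper base change, applied to each $T'_a\to T$, shows that $\RR\epsilon_*$ commutes with restriction to the closed fibres. Taking cohomology on $T_k$ gives the spectral sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{betti}]
By \eqref{psiX}, it is enough to show that for each $q$ and each separated $A$-scheme $T$ of finite type, $\dim\Psi^q(T,M)$ is at most a constant times $\rk M$. We use induction on $q$, the groups being zero for $q<0$.

If $T'\to T$ is elementary, Lemma \ref{stepC} gives
\[
\dim\ker\bigl(\Psi^q(T,M)\to\Psi^q(T',M)\bigr)\leq\sum_{b<q}\dim\Psi^b(T'_{q-b},M).
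\]
By the induction hypothesis, this is at most a constant times $\rk M$. The same is then true for a composite of two elementary morphisms.

Gabber's weak local uniformization theorem \cite[Expos\'e VII, Th\'eor\`eme 1.1]{ILO} applies to a quasi-excellent Noetherian scheme with a nowhere dense closed subset. It provides a finite covering for the alteration topology, hence for the $h$-topology, by regular schemes in which the preimage of the subset is a strict normal crossings divisor.

We apply it to those irreducible components of $T$ which meet $U_T$, keep the other components, and refine by affine open subsets. This gives a finite $h$-covering $(T_i\to T)$ by good schemes. By \cite[Theorem 3.1.9]{Voe}, this covering is refined by an open covering of a proper surjective $T$-scheme. In other words, there is a composite $T''\to T$ of two elementary morphisms which factors through $\bigsqcup T_i$.

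The map $\Psi^q(T,M)\to\Psi^q(T'',M)$ then factors through $\bigoplus_i\Psi^q(T_i,M)$. Its rank is therefore bounded as required by Lemma \ref{stepB}, and its kernel was bounded above.
\end{proof}

We can now apply Lubotzky's criterion \cite[Theorem 0.3]{Lub}. It states that a finitely generated profinite group $\Gamma$ is finitely presented if and only if there is a constant $c$ with
\[
\dim\HH^2(\Gamma,M)\leq c\cdot\dim M
\]
for every prime $\ell$ and every finite irreducible $\Fl[[\Gamma]]$-module $M$.

\begin{proof}[Proof of Theorem \ref{main}.(ii)]
The group $\Gamma=\pi_1^{(p')}(U)$ is finitely generated by Corollary \ref{generation}. Let $M$ be a finite $\Fl[[\Gamma]]$-module. If $\ell=p$, then $\HH^2(\Gamma,M)=0$.

If $\ell\neq p$, the kernel of $\pi_1(U)\to\Gamma$ has no quotient of order $\ell$, so its first cohomology with values in $M$ vanishes. The Hochschild--Serre spectral sequences for this kernel and for the universal cover give injections
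\[
\HH^2(\Gamma,M)\hookrightarrow\HH^2(\pi_1(U),M)\hookrightarrow\HH^2(U,M).
\]
As $M$ is a $p'$-sheaf, Theorem \ref{betti} supplies the required bound.
\end{proof}

\section{Explicit bounds, variants, examples}
\subsection{The Milnor number}
\begin{proof}[Proof of Theorem \ref{milnor}]
Let $\prod_{i=1}^bk[[x_i]]$ be the normalization of $\overline A$. For all large $e$, the element $(x_1^e,\dots,x_b^e)$ lies in the conductor, and hence in $\overline A$. Choose such an $e$ prime to $p$, and lift the element to $t\in A$.

Then $A$ is finite over $R[[t]]$. It is flat over $R[[t]]$, because it is flat over $R$ and $\overline A$ is flat over $k[[t]]$. Since
\[
\overline A[1/t]\cong k((t^{1/e}))^b,
\]
it is \'etale over the prime $\mathfrak{p}=\m_RR[[t]]$. The image of $X\setminus U$ in $\Spec R[[t]]$ does not contain $\mathfrak{p}$, by hypothesis. So some $h\in R[[t]]\setminus\mathfrak{p}$ vanishes on this image and on the branch locus. Its Weierstrass polynomial $P$ gives a projection with $\Spec A[1/P]\subseteq U$.

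The special cover $W_A$ consists of $b$ Kummer covers of degree $e$, so $D(W_A)=R\langle s^{1/e}\rangle^b$ by Lemma \ref{lift}.(iv). It follows that $\cX$ is flat over $\PP^1_R$, and that $C_A$ has exactly $b$ points over $\infty$.

The closed fibre $\cX_k$ is a reduced curve whose normalization is a disjoint union of $b$ projective lines. It is smooth away from one point, where its completed local ring is $\overline A$. By flatness,
\[
\chi(\cO_{\cX_{\overline K}})=\chi(\cO_{\cX_k})=b-\delta.
\]
As $\cX_{\overline K}$ is integral, the genus $g$ of its normalization $C_A$ is at most $\delta-b+1$.

Every cover of $U$ is unramified in codimension one. By Theorem \ref{technical}.(ii) and Theorem \ref{curves}, each finite quotient of $\pi_1(U)$ is generated by
\[
2g+b-1\leq 2\delta-b+1
\]
elements.
\end{proof}

\subsection{Variants and consequences}
\begin{corollary}\label{finitefield}
Let $A_0$ be an excellent henselian local ring with finite residue field. Let $U$ be a connected open subscheme of $\Spec A_0$ whose complement meets every irreducible component in codimension at least two. Then $\pi_1(U)$ is finitely generated.
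\end{corollary}
\begin{proof}
The strict henselization $A$ of $A_0$ is excellent, and it is pro-Galois over $A_0$ with group $\widehat{\mathbb{Z}}$. The kernel of $\pi_1(U)\to\widehat{\mathbb{Z}}$ is the fundamental group of a connected component of the preimage of $U$ in $\Spec A$. It is finitely generated by Theorem \ref{main}.(i), applied to the closure of this component.
\end{proof}

\begin{corollary}\label{uniform}
In the situation of Theorem \ref{main}.(i), there is an integer $d$ with the following properties.
\begin{enumerate}[(i)]
\item $|\HH^1(U,G)|\leq|G|^d$ for every finite group $G$.
\item $\dim\HH^1(U,M)\leq d\cdot\rk M$ for every locally constant sheaf $M$ of finite-dimensional $\Fl$-vector spaces, where $\ell$ is any prime, possibly $p$.
\item The fundamental group of a connected cover of $U$ of degree $n$ is generated by $nd$ elements.
\end{enumerate}
\end{corollary}
\begin{proof}
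Suppose that $\pi_1(U)$ is generated by $d$ elements. A homomorphism or a crossed homomorphism is determined by its values on them, which gives (i) and (ii). Part (iii) follows from Schreier's formula.
\end{proof}

\subsection{Examples}
\subsubsection*{Example 1: Surface singularities}
Let $A=k[[x,y,z]]/(f)$ be normal, and suppose that $f(x,y,0)$ is reduced. Theorem \ref{milnor} applies to the punctured spectrum with $R=k[[z]]$. The same holds for $A=V[[x,y]]/(f)$, where $V$ is a complete discrete valuation ring with residue field $k$ and $f$ has reduced image in $k[[x,y]]$.

For $f=xy-z^n$ the bound is $1$. It is attained when $n>1$ is prime to $p$.

For the cone over a smooth plane curve of degree $e$, a general hyperplane section gives the bound $(e-1)^2$. The local fundamental group surjects onto that of the curve, so it needs at least $(e-1)(e-2)$ generators. The bound is thus asymptotically sharp in every characteristic.

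\subsubsection*{Example 2: Wild quotient singularities}
Let a finite group $G$ act on $k[[x,y]]$ by $k$-automorphisms, freely on the punctured spectrum. Its order may be divisible by $p$. Let $A$ be the ring of invariants, and let $f$ be a nonzero element of its maximal ideal such that $A/fA$ is reduced. Taking $R=k[[f]]$ in Theorem \ref{milnor}, we find that $G$ is generated by $\mu(A/fA)$ elements.

\subsubsection*{Example 3: Complements of hypersurfaces}
Let $A=k[[t_1,\dots,t_d]]$, and let $U$ be the complement of a hypersurface of multiplicity $e$, with arbitrary singularities. After a linear change of coordinates, the hypersurface is defined by a Weierstrass polynomial $P$ of degree $e$. This gives a projection of degree one, so $C_A=\PP^1_{\overline K}$, and there are at most $e+1$ branch points. Hence $\pi_1^t(U;X)$ is generated by $e$ elements. This is the bound which the method of Zariski and van Kampen gives over the complex numbers.

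\begin{thebibliography}{99}
\bibitem{AHLS} P.~Achinger, K.~H\"ubner, M.~Lara, J.~Stix, \emph{Tame fundamental groups of rigid spaces}, arXiv:2608.12601.
\bibitem{Artin} M.~Artin, \emph{Coverings of the rational double points in characteristic $p$}, in: Complex analysis and algebraic geometry, Iwanami Shoten, 1977.
\bibitem{Bei} A.~Beilinson, \emph{On the derived category of perverse sheaves}, in: Lecture Notes in Math. 1289, Springer, 1987.
\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{CS} S.~D.~Cutkosky, H.~Srinivasan, \emph{Local fundamental groups of surface singularities in characteristic $p$}, Comment. Math. Helv. 68 (1993).
\bibitem{Epp} H.~Epp, \emph{Eliminating wild ramification}, Invent. Math. 19 (1973).
\bibitem{ESS} H.~Esnault, M.~Shusterman, V.~Srinivas, \emph{Finite presentation of the tame fundamental group}, Selecta Math. 28 (2022).
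\bibitem{EGA3} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES 11 (1961).
\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.
\bibitem{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.
\bibitem{GM} A.~Grothendieck, J.~P.~Murre, \emph{The tame fundamental group of a formal neighbourhood of a divisor with normal crossings on a scheme}, Lecture Notes in Math. 208, Springer, 1971.
\bibitem{Har80} D.~Harbater, \emph{Moduli of $p$-covers of curves}, Comm. Algebra 8 (1980).
\bibitem{Har03} D.~Harbater, \emph{Patching and Galois theory}, in: Galois groups and fundamental groups, MSRI Publ. 41, Cambridge Univ. Press, 2003.
\bibitem{Illusie} L.~Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P.~Deligne)}, Ast\'erisque 82--83 (1981).
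\bibitem{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).
\bibitem{Katz86} N.~Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier 36 (1986).
\bibitem{Katz93} N.~Katz, \emph{Affine cohomological transforms, perversity, and monodromy}, J. Amer. Math. Soc. 6 (1993).
\bibitem{Katz01} N.~Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).
\bibitem{LSS} M.~Lara, V.~Srinivas, J.~Stix, \emph{Fundamental groups of proper varieties are finitely presented}, arXiv:2303.11161.
\bibitem{Laumon} G.~Laumon, \emph{Comparaison de caract\'eristiques d'Euler--Poincar\'e en cohomologie $\ell$-adique}, C. R. Acad. Sci. Paris 292 (1981).
\bibitem{Lub} A.~Lubotzky, \emph{Pro-finite presentations}, J. Algebra 242 (2001).
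\bibitem{Org03} F.~Orgogozo, \emph{Alt\'erations et groupe fondamental premier \`a $p$}, Bull. Soc. Math. France 131 (2003).
\bibitem{Org19} F.~Orgogozo, \emph{Constructibilit\'e et mod\'eration uniformes en cohomologie \'etale}, Compos. Math. 155 (2019).
\bibitem{Saidi} M.~Sa\"idi, \emph{On \'etale fundamental groups of formal fibres of $p$-adic curves}, Tohoku Math. J. 72 (2020).
\bibitem{Serre} J.-P.~Serre, \emph{Linear representations of finite groups}, Springer, 1977.
\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.
\bibitem{Voe} V.~Voevodsky, \emph{Homology of schemes}, Selecta Math. 2 (1996).
\end{thebibliography}
\end{document}
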